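# The moduli space of unordered points in $\mathbf P^3$ is not rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** For large odd $m$, the moduli space of $m$ unordered points in $\mathbf P^3$ is shown to be a birationally superrigid Fano variety. It is therefore not rational, although its product with $\mathbf P^{15}$ is. The main step computes the syzygies of a log canonical centre on configurations with many collinear points.

0. Introduction
1. Invariant subvarieties and their fibres
2. Symmetric centres
3. Syzygies on collinear configurations
4. The syzygies as representations
5. Centres of large codimension
6. Proof of the main results

References

## 0. Introduction

**0.1** Consider $m$ points in $\mathbf P^n$ up to projective equivalence. If the points are labelled, their moduli space is rational, because the first $n+2$ of them can be moved to a standard frame. Forgetting the labels gives
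$$\mathrm{Sym}^m(\mathbf P^n)/\!/PGL_{n+1}.$$
Is this variety still rational?

For $n=1$ it is the moduli space of binary forms, and the answer is yes [Katsylo 1985], [Bogomolov, Katsylo 1986]. Katsylo also proved rationality for seven points in the plane, cf. [Böhning 2009]. By association [Dolgachev, Ortland 1988] these results cover $m\le 7$ points in $\mathbf P^3$. The general question has remained open. It is singled out in [Levy 2011] as the obstacle to proving rationality of the moduli of endomorphisms of $\mathbf P^n$. We show that the answer is no.

**0.2 Theorem.** *For every sufficiently large odd $m$,
$$Y=\mathrm{Sym}^m(\mathbf P^3)/\!/PGL_4$$
is a birationally superrigid Fano variety of dimension $3m-15$. In particular $Y$ is not rational. On the other hand $Y\times\mathbf P^{15}$ is rational.*

Superrigid means that $Y$ is $\mathbf Q$-factorial and terminal of Picard number one, and that every birational map from $Y$ to a Mori fibre space is an isomorphism.

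**0.3 Corollary.** *Let $N_m\subset GL_m$ be the group of monomial matrices. For large odd $m$, the field of invariants of $GL_4\times N_m$ on the space of $4\times m$ matrices is stably rational but not rational.*

**0.4** The first stably rational, irrational complex varieties were the threefolds of [BCSS 1985]. Recent examples come from the stably rational cubic threefolds of Tschinkel and Zhang, cf. [Gong, Xu 2026]. We know of no earlier example which is birationally rigid, or which is the quotient of a linear representation. The lack of a method for such quotients is discussed in the introduction of [Böhning 2009].

Our group is not connected. We do not compute the bound on $m$, and we make no claim for even $m$ or for $n\neq3$.

**0.5** We use the Noether–Fano method of [Iskovskikh, Manin 1971]. A mobile linear system on $Y$ gives an invariant ideal on $(\mathbf P^3)^m$, whose singularities have to be bounded. There are two cases.

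Suppose first that a log canonical centre has bounded codimension. Letting many of the points move on a line, we obtain a subscheme of bounded degree in a large projective space. It is arithmetically Cohen–Macaulay, in the spirit of [Barth, Van de Ven 1974]. Invariance rules out linear syzygies and forces certain Betti numbers to be at least four. No free resolution meets these conditions.

For centres of large codimension we bound the size of an $S_m$-orbit by the number of sections of a small linear system. This reduces the problem to centres which are symmetric in most of the points. Comparing a non-klt locus with a count of sections is familiar from [Zhuang 2020].

**0.6 Notation.** We work over $\mathbf C$. Put $V=\mathbf C^4$ and $G=SL(V)$, and let $\mathbf P$ be the space of lines in $V$. For $I\subset[m]=\{1,\dots,m\}$ put $X_I=\mathbf P^I$ and $H_I=\sum_{i\in I}H_i$, where $H_i$ is the hyperplane class of the $i$-th factor. We write $X$ and $H$ for $I=[m]$, and keep the letter $H$ for restrictions to subproducts. The image of $p\in X$ in $X_I$ is $p_I$. The symmetric and alternating groups of $I$ are $S_I$ and $A_I$.

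The integer $m$ is always odd and large. A configuration is stable if each proper linear subspace of dimension $r$ contains fewer than $(r+1)m/4$ of its points. All semistable configurations are stable, and $PGL_4$ acts freely on the stable locus $X^s$, whose complement has codimension at least two. So $\tilde Y=X^s/PGL_4$ is smooth and projective, $-K_{\tilde Y}=4H$ is ample, and $Y=\tilde Y/S_m$.

## 1. Invariant subvarieties and their fibres

**1.1** A *$\mathbf Q$-ideal of degree $\lambda$* on $X$ is a formal sum $\Delta=\sum c_j\mathfrak a_j$ of nonzero ideal sheaves, with rational $c_j\geq0$, such that $\mathfrak a_j(e_jH)$ is globally generated and $\lambda=\sum c_je_j$. Let $\mathcal J(\Delta)$ be its multiplier ideal and $Z(\Delta)$ the scheme which this defines, cf. [Lazarsfeld 2004]. The log discrepancy of a divisorial valuation $v$ is denoted by $A(v)$.

A *centre* of $\Delta$ is the centre of a divisorial valuation with $v(\Delta)=A(v)$, such that $\Delta$ is log canonical (lc) at its generic point. Where $\Delta$ is lc, an intersection of centres is a union of centres, and minimal centres are normal and Cohen–Macaulay [Kawamata 1997, 1998].

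By Nadel vanishing, $\mathcal J(\Delta)(\sum a_iH_i)$ has no higher cohomology if all $a_i>\lambda-4$. The resolution of the diagonal of $X$ then gives:
$$\mathcal J(\Delta)(bH)\text{ is globally generated for every integer }b>\lambda.\tag{1.1.1}$$

**1.2 Lemma.** *Given $e$ and $c$, there is a $\delta>0$ such that the following holds for large $m$. Let $Z\subset X$ be a $G\times S_m$-invariant zero set of sections of $eH$. Suppose that $|F|\le\delta m$, and that for some $x\in X_F$ the fibre $Z_x\subset X_{F^c}$ has a component of codimension at most $c$. Then $Z$ has a component of codimension at most $c$.*

*Proof.* Let $c'$ be the codimension of the given component. One of its multidegrees is nonzero. So there are $I\subset F^c$ with $|I|\le c'$, and a product $\Lambda\subset X_I$ of linear spaces with $\dim\Lambda=c'$, such that $Z_x$ meets $g\Lambda\times\{y\}$ for all $g\in G^I$ and all $y$. Put
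$$Z'=\{y\in X_{I^c}\mid Z\text{ meets }g\Lambda\times\{y\}\text{ for all }g\in G^I\}.$$
This set is $G\times S_{I^c}$-invariant. It is cut out by resultants, which are sections of $e'H$ with $e'$ bounded in terms of $e$ and $c$.

Now $Z'$ contains every configuration which extends $x$, and the closure of $Gx$ contains $(q,\dots,q)$ for every $q\in\mathbf P$. Hence $Z'$ contains all configurations with $|F|$ equal points.

Choose $q_1,\dots,q_u$ whose $e'$-th powers form a basis of $S^{e'}V$. If $\delta m\le(m-c)/u$, every configuration with entries among the $q_i$ lies in $Z'$. A section of $e'H$ which vanishes on all these configurations is zero. Thus $Z'=X_{I^c}$, and Kleiman's transversality theorem gives $\operatorname{codim}Z\le c'$. $\square$

**1.3 Lemma.** *Let $S$ be smooth and let $Q$ be smooth and projective. Let $\Delta=\sum c_j\mathfrak a_j$ be a $\mathbf Q$-ideal on $S\times Q$, where $\mathfrak a_j\otimes L_j$ is generated by sections locally over $S$, for line bundles $L_j$ on $Q$. Put $\theta=\sum c_jL_j$.*

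*Let $W$ be a centre, and let $\Phi\subset Q$, of dimension $f$, be its general fibre over its image in $S$. Let $D_1,\dots,D_f$ be base point free divisors on $Q$, and let $L$ be a line bundle such that $L-K_Q-\theta-\sum D_j$ is ample. Then*
$$D_1\cdots D_f\cdot\Phi\le h^0(Q,L).$$

*Proof.* Choose the $D_j$ general. They meet $\Phi$ in $D_1\cdots D_f\cdot\Phi$ distinct points $z$. Near these points $\Delta+\sum D_j$ is lc, and $W'=W\cap\bigcap D_j$ is a union of its centres.

For $0<\eta'\ll\eta\ll1$, the scheme
$$Z=Z\big((1-\eta')(\Delta+\textstyle\sum D_j)+\eta I_{W'}\big)$$
therefore has support $W'$ near the points $z$. So they are isolated in their fibre of $\pi\colon Z\to S$. By relative Nadel vanishing, $H^0(Q,L)\otimes\mathcal O_S$ maps onto $\pi_*(L|_Z)$. By Stein factorization, this sheaf maps onto the direct sum of the fibres of $L$ at the points $z$. $\square$

## 2. Symmetric centres

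We need the following case of [Dixon, Mortimer 1996], Theorem 5.2B.

**2.1 Lemma.** *Let $m\geq11$ be odd and $1\le r\le m/2$. A subgroup of $S_m$ of index less than $\binom mr$ contains $A_B$ for some $B$ with $|B^c|<r$.*

On a centre with such a symmetry, the points of $B$ move almost freely on one variety.

**2.2 Proposition.** *There is an absolute constant $k$ with the following property. Let $W$ be a centre of a $\mathbf Q$-ideal of degree less than $8$, invariant under $A_B$, where $|B|\ge3k$. Then there are disjoint sets $I,I'\subset B$ of at most $k$ elements, and for general $p\in W$ an irreducible variety $\Sigma_p\subset\mathbf P$ of degree at most $k$, such that*

*i) $p_a\in\Sigma_p$ for all $a\in B$;*

*ii) $\Sigma_p$ is determined by $p_{I'}$;*

*iii) the image of $W$ in $X_{I^c}$ contains $\{p_{B^c}\}\times\Sigma_p^{B\setminus I}$.*

*Proof.* Let $p$ be the generic point of $W$, and work in an algebraic closure of $\mathbf C(W)$. For $J\subset B$ let $\Omega_J$ be the algebraic closure of $\mathbf C(p_{J^c})$. For $a\in J$ let $\Sigma_{a,J}$ be the smallest subvariety of $\mathbf P$ which is defined over $\Omega_J$ and contains $p_a$. It grows with $J$, and its dimension depends only on $|J|$.

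Fix $j_0$ such that $j!/2>165^j$ for $j\ge j_0$. For some $j$ between $j_0$ and $j_0+3$, the dimension is the same for $|J|=j$ and $|J|=j+1$. Adding and removing one index at a time, we see that $\Sigma_a=\Sigma_{a,J}$ does not depend on the choice of $J\ni a$ of these sizes.

Fix $I\subset B$ with $|I|=j$. Apply (1.3) with $Q=X_I$ and $L=8H_I$. Every multidegree of the generic fibre of $W\to X_{I^c}$ is then at most $h^0(L)=165^j$. The geometric components of this fibre are conjugate, so there are at most $165^j$ of them. The component through $p_I$ projects onto $\Sigma_a$ for $a\in I$. Hence $\deg\Sigma_a\le165^j$.

The relation $\Sigma_a=\Sigma_b$ is $A_B$-invariant, so the $\Sigma_a$ are all equal or all distinct. In the second case $A_I$ would produce $j!/2$ components of the fibre. Thus they all equal one variety $\Sigma$, which proves i).

The smallest field of definition $\Omega$ of $\Sigma$ lies in every $\Omega_J$ with $|J|=j+1$. For $a\in B\setminus I$, the point $p_a$ is generic on $\Sigma$ over $\Omega_{I\cup\{a\}}$. So these $p_a$ are independent generic points of $\Sigma$ over $\Omega(p_{B^c})$. This is iii).

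Finally let $d=\deg\Sigma$. A form of degree $d$ which vanishes at $\binom{d+3}3$ of these points vanishes on $\Sigma$, and such forms cut out $\Sigma$. This gives ii). $\square$

**2.3 Proposition.** *There are constants $0<\epsilon_0,\delta_0<1$ with the following property. In (2.2), suppose that the $\mathbf Q$-ideal has degree $\lambda\le4+\epsilon_0$, that each $\mathfrak a_j(e_jH)$ is generated by $G$-invariant sections, and that $|B|\ge(1-\delta_0)m$. Then, for large $m$, $\Sigma_p$ is a linear space.*

*Proof.* Suppose that $\Sigma_p$ has degree $d\ge2$, so that its dimension $r$ is $1$ or $2$. Choose general affine coordinates $(y,z)\in\mathbf A^r\times\mathbf A^{3-r}$ on $\mathbf P$. Put $B'=B\setminus(I\cup I')$ and $N=(3-r)|B'|$, and let
$$S=X_{B^c\cup I'}\times(\mathbf A^r)^{B'},\qquad Q=\mathbf P^N\times X_I,$$
where $\mathbf P^N$ compactifies the $z$-coordinates of the points of $B'$. Then $S\times Q$ and $X$ share an open set which meets $W$.

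By invariance under the diagonal torus, an invariant section of $eH$ has total degree $em/4$ in each of the four homogeneous coordinates. So the $\mathbf Q$-ideal extends to $S\times Q$ with
$$\theta=\tfrac14(3-r)\lambda m\,h+\lambda H_I,$$
where $h$ is the hyperplane class of $\mathbf P^N$.

By ii), the $z$-coordinates are constant on each component of the general fibre of $W$ over $S$. By iii), they take $d^{|B'|}$ values. Apply (1.3) with all $D_j=H_I$ and
$$L=bh+(3k+5)H_I,\qquad b=\max\big(0,\lceil(3-r)\lambda m/4\rceil-N\big).$$
We get $2^{|B'|}\le C\binom{N+b}{b}$ for an absolute constant $C$. Here $N\le2m$ and $b\le(\epsilon_0+2\delta_0)m+O(1)$. For small $\epsilon_0,\delta_0$ and large $m$ the inequality fails. $\square$

## 3. Syzygies on collinear configurations

This section and the next prove the following result.

**3.1 Theorem.** *Given $c_0$, the following holds for large odd $m$. Let $\Delta$ be a $\mathbf Q$-ideal of degree less than $8$, whose ideals are $G\times S_m$-invariant and vanish in codimension at least two. Then every component of $Z(\Delta)$ has codimension greater than $c_0$.*

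**3.2** Assume the contrary. Fix an integer $K\ge\max(c_0,3k)$, independent of $m$. A further absolute lower bound on $K$ is imposed in (4.2).

By symmetry, $Z(\Delta)$ dominates $X_{[K]^c}$. Scale $\Delta$ down until it is lc, but not klt, on the generic fibre of $X\to X_{[K]^c}$. Let $W$ be a dominating centre of smallest dimension, and let $c\ge2$ be its codimension. Let $\mathcal W$ be the union of the $S_m$-translates of $W$. It is $G$-invariant because $G$ is connected. Over a dense open $U\subset X_{[K]^c}$ it is a disjoint union of minimal centres, hence Cohen–Macaulay.

Choose a small $\eta>0$, and then the least $\eta'$ such that
$$\Delta'=(1-\eta')\Delta+\eta I_{\mathcal W}$$
is lc over $U$. The degree of $\Delta'$ is still less than $8$. The invariant scheme $Z=Z(\Delta')$ is cut out by sections of $8H$, and it coincides with $\mathcal W$ over $U$. Any component of $Z$ of codimension at most $K$ has a translate which dominates $X_{[K]^c}$. So it is a component of $\mathcal W$.

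We claim that
$$c\le3k.\tag{3.2.1}$$
Each component of $\mathcal W$ dominates $X_{J^c}$ for some $J$ with $|J|=K$. By Bézout's theorem there are therefore at most $C(K)\binom mK$ components. By (2.1), $W$ is invariant under some $A_B$ with $|B^c|\le K$.

Since $W$ dominates $X_{[K]^c}$, the variety $\Sigma_p$ of (2.2) is $\mathbf P$. So a fibre of $W$ over $X_{B^c}$ has codimension at most $3k$. By (1.2), $Z$ has a component of codimension at most $3k\le K$. This proves the claim.

Fix a line $\ell\subset\mathbf P$, and let
$$q\colon\ell^n\to\mathrm{Sym}^n\ell=\mathbf P^n$$
be the quotient map. Note that $q^*\mathcal O(1)=\mathcal O(H)$.

**3.3 Lemma.** *Let $c\le n\le K$, and let $y\in X_{[n]^c}$ be general. Then $Z\cap(\ell^n\times\{y\})=q^{-1}(Z_{n,y})$, where $Z_{n,y}\subset\mathbf P^n$ is nonempty, reduced and Cohen–Macaulay, of codimension $c$ and degree at most $8^c$.*

*Proof.* For $J\subset[m]$ with $|J|\le c$, a *minor on $J$* is a $c\times c$ determinant $\det(\xi_ag_b)$. Here the $g_b$ are sections of $I_Z(8H)$, and each $\xi_a\in\mathfrak{sl}(V)$ acts on one factor with index in $J$. Let $Z^\sharp\subset Z$ be the common zero set of all products of $n+1$ minors on pairwise disjoint sets.

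Suppose that $W\subset Z^\sharp$. Take a maximal collection of disjoint sets which carry minors not vanishing on $W$. Their union $F$ has at most $cn$ elements, and all minors on sets disjoint from $F$ vanish on $W$. Then $W\to X_F$ is not generically smooth, so it is not dominant and has a fibre of codimension less than $c$. This contradicts (1.2).

Hence $Z^\sharp$ has codimension greater than $c$. By (1.2), every fibre of $Z\to X_{[n]}$ has codimension at least $c$, and every fibre of $Z^\sharp$ has codimension greater than $c$. At a point outside $Z^\sharp$, some minor on a set disjoint from $[n]$ is nonzero.

It follows that over $U$ each component of $Z\cap(\ell^n\times X_{[n]^c})$ has codimension $c$, dominates $\ell^n$, and is generically reduced. So $Z\cap(\ell^n\times\{y\})$ is reduced and Cohen–Macaulay of codimension $c$, with no component in a diagonal.

It is also nonempty. Indeed, from $c$ disjoint sets with nonzero minors we can pick one direction each, so that these directions again give a nonzero minor. Thus $W$ has positive intersection number with a product of $c$ lines.

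Let $Z_{n,y}$ be the image under $q$. As a quotient by $S_n$, it is Cohen–Macaulay. Its preimage is reduced, because $q$ is flat, and étale outside the diagonals. The bound on the degree is Bézout's theorem on $\ell^n$. $\square$

Let $\mathrm{Tor}^{(n)}_{i,a}$ be the space of minimal $i$-th syzygies of degree $a$ of the homogeneous coordinate ring of $Z_{n,y}$.

**3.4 Lemma.** *There are absolute constants $n_0,\beta_0$ such that, for $n_0\le n\le K$, the scheme $Z_{n,y}$ is arithmetically Cohen–Macaulay, its Betti numbers have sum at most $\beta_0$, and $\mathrm{Tor}^{(n)}_{i,a}=0$ for $a>7$.*

*Proof.* Let $R$ be the coordinate ring of $\mathbf P^n$ and $I$ the ideal of $Z_{n,y}$. The cones obtained from $c+1$ general projections generate an ideal $I_0$ with
$$I=\operatorname{Ann}\operatorname{Ext}^c(R/I_0,R).$$
By (3.2.1) and (3.3), the number and the degrees of these cones are absolutely bounded.

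By [Ananyan, Hochster 2020], forms of bounded number and degree lie in a subring generated by a regular sequence of forms of bounded length and degree. The ring $R$ is flat over this subring. So $I$ and its minimal resolution are extended from the subring, and the Betti numbers are bounded.

For $i>c$ the module $\operatorname{Ext}^i(R/I,R)$ has finite length, because $Z_{n,y}$ is Cohen–Macaulay. It is also extended from the subring. So it vanishes once $n$ exceeds the length of the regular sequence. We also take $n_0\geq 3k+8$.

Let $\tau$ be the largest degree in the resolution. It occurs only in the last module, since the dual complex is again a minimal resolution. Pull the resolution back to $\ell^n$ and twist by $(\tau-2)H$. The only terms with higher cohomology are the copies of $\mathcal O(-2H)$ in the last module, and they have only $H^n$. Hence the higher cohomology of $I_Z((\tau-2)H)$ on $\ell^n\times\{y\}$ is nonzero, and concentrated in degree $n-c+1\ge2$.

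Now deform $\ell^n$ to a product of general lines. The restrictions of $I_Z$ form a flat family. The cohomology in degree $n-c+1$ persists, because the two neighbouring groups vanish. On the general product, $I_Z$ restricts to the multiplier ideal of the restriction of $\Delta'$. By Nadel vanishing its twist by $bH$ has no higher cohomology for $b\ge6$. Thus $\tau\le7$. $\square$

## 4. The syzygies as representations

Let $G_\ell\subset G$ be the stabilizer of $\ell$. Every $G_\ell$-orbit of lines has $\ell$ in its closure.

We call an open set *big* if its complement has codimension at least two. An open subset of $X_J$ which contains a line in each coordinate direction is big.

A sheaf is *trivial along* a subvariety if it is locally free near the subvariety and has trivial restriction to it. This is an open condition in families of lines, or of products of lines.

**4.1 Lemma.** *Let $\mathcal F$ be a reflexive sheaf on $X_J$, where $|J|\ge2$, with $g^*\mathcal F\cong\mathcal F$ for all $g\in G_\ell$. Suppose that, for any two factors, $\mathcal F$ is trivial along $\ell\times\ell\times\{y\}$ for general $y$. Then $\mathcal F$ is trivial.*

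*Proof.* Let $\pi$ be the projection which forgets one factor. For general $y$ in its target, the restriction $\mathcal F_y$ to the fibre $\mathbf P$ is reflexive, and trivial along $\ell$.

Let $\ell'$ be a general line in a second factor, and let $y'$ be general in the remaining ones. Then $\mathcal F$ is trivial along $\ell\times\ell'\times\{y'\}$. So it is trivial along $\{x\}\times\ell'\times\{y'\}$ for $x$ in a big open subset of $\mathbf P$. Consequently the sheaves $\mathcal F_y$, for general $y\in\ell'\times\{y'\}$, agree on a big open set and are isomorphic.

Changing one coordinate at a time, we find that all general $\mathcal F_y$ are isomorphic to one sheaf $\mathcal E$. Then $g^*\mathcal E\cong\mathcal E$ for $g\in G_\ell$. The lines along which $\mathcal E$ is trivial form an open $G_\ell$-invariant set which contains $\ell$. So $\mathcal E$ is trivial along every line, and is therefore trivial by [OSS 1980], Theorem I.3.2.1.

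Next let $y$ be a point of codimension one in the target of $\pi$. The sheaf $\mathcal F_y$ is torsion free. It is trivial along $\ell$, since this holds over a big open set. Both maps
$$\pi_*\mathcal F\otimes\mathbf C(y)\to H^0(\mathcal F_y)\to H^0(\mathcal F_y|_\ell)$$
are injective. For the first this follows from flatness. For the second, a section which vanishes on $\ell$ vanishes there to every order, as the conormal bundle of $\ell$ is negative. The outer spaces both have dimension $\operatorname{rk}\mathcal F$.

So $\pi^*\pi_*\mathcal F\to\mathcal F$ is an isomorphism in codimension one, and hence everywhere. Thus $\mathcal F$ is a pullback along each of these projections, which makes it trivial. $\square$

**4.2** We now let $y$ vary in (3.4). For an $S_n$-equivariant complex $\mathcal G$ on $\ell^n\times S$, with projection $\pi$ to $S$, put
$$\Psi_a(\mathcal G)=R\pi_*\big(\mathcal G\otimes q^*\Omega^a_{\mathbf P^n}(a)\big)^{S_n}.$$
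This functor commutes with derived base change. For $0\le a,b\le n$, Bott's formula shows that $\Psi_a(\mathcal O(-bH_{[n]}))$ is $\mathcal O_S$ in degree $a$ if $a=b$, and zero otherwise.

Put $X'=X_{[n]^c}$. For $a\le7$ let $\mathcal B_a$ be $\Psi_a$ of the derived restriction of $\mathcal O_Z$ to $\ell^n\times X'$. It is a $G_\ell\times S_{[n]^c}$-equivariant perfect complex on $X'$.

Let $n+j\le K$, and let $y$ be general. By (3.3), the restriction of $\mathcal B_a$ to $\ell^j\times\{y\}$ is computed from the minimal resolution on $\mathbf P^{n+j}$. Its cohomology sheaf in degree $a-i$ is
$$\mathrm{Tor}^{(n+j)}_{i,a}\otimes\mathcal O(-aH).\tag{4.2.1}$$

By semicontinuity, the Betti numbers do not decrease with $n$. Their sum is at most $\beta_0$. So, if $K$ exceeds an absolute constant, there is an $n\ge n_0$ with $2n+1\le K$ such that they are the same for $n$ and $2n+1$. We fix this $n$.

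Let $U_\ell\subset X'$ be the largest open set on which all cohomology sheaves of the $\mathcal B_a$ are locally free. It contains $\ell^j\times\{y\}$ for $j\le n+1$ and general $y$, because the fibre cohomology has its generic dimension there. In particular it is big. Applying (4.1) to reflexive hulls, we get
$$\mathcal H^{a-i}(\mathcal B_a)=T_{i,a}\otimes\mathcal O(-aH)\quad\text{on }U_\ell.$$
Here $T_{i,a}$ is a representation of $G_\ell\times S_{[n]^c}$, of the same dimension as $\mathrm{Tor}^{(n)}_{i,a}$.

The symmetric group acts trivially on $T_{i,a}$. Indeed, for $j=2$ the sheaf (4.2.1) is pulled back from $\mathrm{Sym}^2\ell$, so a transposition acts trivially on its fibres along the diagonal. A scalar $\zeta\in G$ acts on $T_{i,a}$ by $\zeta^{-am}$.

**4.3 Lemma.** *The minimal resolution of the coordinate ring of $Z_{n,y}$ has no nonzero linear entries.*

*Proof.* The contraction $\Omega^{a+1}(a+1)\to\Omega^a(a)\otimes H^0(\mathcal O(1))$ induces a map
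$$T_{i+1,a+1}\otimes\mathcal O(-(a+1)H)\to T_{i,a}\otimes H^0(\mathbf P^n,\mathcal O(1))\otimes\mathcal O(-aH).$$
At a general $y$ this is, up to sign, the corresponding linear part of the differential, cf. [Beilinson 1978]. Since $U_\ell$ is big, the map is an invariant element of
$$\mathrm{Hom}(T_{i+1,a+1},T_{i,a})\otimes H^0(\mathbf P^n,\mathcal O(1))\otimes(V^*)^{\otimes(m-n)}.$$

If it is nonzero, it yields a nonzero $G_\ell$-submodule of $S^{m-n}V^*$ of dimension at most $\beta_0^2(n+1)$. But such a submodule contains a highest weight vector, and therefore all of $S^{m-n}(\ell^\perp)$. This space has dimension $m-n+1$, a contradiction for large $m$. $\square$

**4.4 Lemma.** *If $T_{i,a}\ne0$ and $a$ is not divisible by $4$, then $\dim T_{i,a}\ge4$.*

*Proof.* Choose a maximal torus $\mathbb T\subset G_\ell$ and an element $w$ of its normalizer in $G$. Put $\ell'=w\ell$. Restrict $\mathcal O_Z$, in the derived sense, to $\ell^n\times(\ell')^n\times X_{[2n]^c}$, and apply $\Psi_a$ in both groups of $n$ variables. Let $\mathcal C$ be the resulting cohomology sheaf in degree $2a-i$.

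The set $U_\ell$ is open and $G_\ell$-invariant, and contains some $\ell^{n+1}\times\{y\}$. So it contains some $(\ell')^n\times\ell\times\{y'\}$. By symmetry, the points $y''\in X_{[2n]^c}$ with $(\ell')^n\times\{y''\}\subset U_\ell$ form a big open set. On this set,
$$\mathcal C\cong T_{i,a}\otimes\mathcal O(-aH)$$
as $\mathbb T$-equivariant sheaves.

Exchanging the two lines gives the same formula on another big open set, with $T_{i,a}$ twisted by $w$. Taking sections of $\mathcal C(aH)$ over the intersection, we see that the weights of $T_{i,a}$ are invariant under the Weyl group $S_4$.

Since $m$ is odd, $am$ is not divisible by $4$. The action of the scalars then shows that no weight is zero. A nonzero weight has at least four conjugates. $\square$

**4.5** *Proof of* (3.1). Let
$$0\leftarrow R/I\leftarrow R\leftarrow F_1\leftarrow\dots\leftarrow F_c\leftarrow0$$
be the minimal resolution. By (4.3), the smallest degree increases by at least two at each step. So does the largest degree, since the dual complex is also a minimal resolution. All degrees are at most $7$, so $c\le3$.

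Let $c=2$. The generators have degree at most $5$. By Hilbert–Burch they are the maximal minors of a $(\rho+1)\times\rho$ matrix whose entries have degree at least two. So $\rho\le2$, and all Betti numbers are at most three. By (4.4), all degrees in $F_1$ and $F_2$ equal $4$, which is absurd.

Let $c=3$. The generators have degree $2$ or $3$. If there is a quadric, then by (4.4) there are at least four. An Artinian reduction has three variables, and four ternary quadrics have a linear syzygy because $4\cdot3>10$. This contradicts (4.3).

So the resolution is pure, with degrees $3,5,7$. If the ranks are $b_1,b_2,b_3$, then $(1-t)^3$ divides $1-b_1t^3+b_2t^5-b_3t^7$. This forces $b_1=35/8$, which is impossible. $\square$

## 5. Centres of large codimension

Let $\mathfrak a$ be an $S_m$-invariant ideal, generated by $G$-invariant sections of $eH$, which vanishes in codimension at least two. Put $\Delta=\frac1e\mathfrak a$. The constants in this section do not depend on $\mathfrak a$ or $e$.

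**5.1 Proposition.** *There is a constant $0<\delta_1<1/4$ such that the following holds for large odd $m$. No irreducible subvariety $C\subset Z((4+\epsilon_0)\Delta)$ which meets $X^s$ is invariant under a group $A_B$ with $|B|\ge(1-\delta_1)m$.*

*Proof.* Suppose that $C$ exists. Let $\lambda\le4+\epsilon_0$ be the log canonical threshold of $\Delta$ at its generic point. Let $W$ be the smallest centre of $\lambda\Delta$ which contains $C$. It is $A_B$-invariant, and for $\delta_1\le\delta_0$ the variety $\Sigma_p$ is linear by (2.3).

The general point of $W$ is stable and $|B|>3m/4$, so $\Sigma_p=\mathbf P$. Hence a fibre of $W$ over $X_{B^c}$ has codimension at most $3k$. For small $\delta_1$, (1.2) gives a component of $Z(\lambda\Delta)$ of codimension at most $3k$. This contradicts (3.1). $\square$

**5.2 Theorem.** *There is a constant $\epsilon>0$ such that $Z((4+\epsilon)\Delta)\cap X^s=\emptyset$ for large odd $m$.*

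*Proof.* Choose a rational $t$ with $0<t<1/2$ and
$$(4+t)/(1-2t)\le4+\epsilon_0.$$
Choose a rational $\sigma$ with $0<\sigma<1/16$, so small that for $s=\lfloor\sigma m\rfloor$ and large $m$
$$\frac{m!}{(m-3s)!\,s!^3}<\binom m{\lfloor\delta_1m\rfloor}.\tag{5.2.1}$$
Put $\epsilon=\sigma t$, and suppose that the assertion fails.

We add a plane $h$ to the configuration. The quotient
$$\mathcal X=(X^s\times\check{\mathbf P})/PGL_4$$
is a smooth $\mathbf P^3$-fibration over $\tilde Y$. Let $\xi$ be the $\mathbf Q$-divisor class given by the hyperplane class of $\check{\mathbf P}$. Then $K_{\mathcal X}=-4H-4\xi$.

The divisor $\partial=\sum_i\{h(p_i)=0\}$ has class $H+m\xi$. It has normal crossings, so $v(\partial)\le A(v)$ for all $v$.

The class
$$L=H+(m-4s)\xi$$
is a line bundle on $\mathcal X$, with space of sections $\mathrm{Hom}_G(S^{m-4s}V^*,(V^*)^{\otimes m})$. Counting vectors of the relevant weight shows that $h^0(L)$ is at most the left side of (5.2.1).

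A stable configuration contains $s$ disjoint bases of $V$. The product of their determinants, and of the $h(p_i)$ for the remaining points, is a section of $L$. So the base locus of $L$ contains no fibre of $\mathcal X\to\tilde Y$.

Take $\gamma$ rational and slightly larger than $(4st-4)/m$. Then $\epsilon<\gamma<t$. Put $\beta=t-\gamma$. For $0\le\lambda\le4+\epsilon$ the class
$$R_\lambda=tL-K_{\mathcal X}-\beta\partial-\lambda H=(\gamma+4-\lambda)H+(\gamma m-4st+4)\xi$$
is ample, since the coefficient of $\xi$ is positive and as small as we wish.

Let $\mu\colon\mathcal X'\to\mathcal X$ be an $S_m$-equivariant log resolution of $\mathfrak a$, $\partial$ and $|L|$. After blowing up strata, we may assume that distinct boundary components in the same $S_m$-orbit are disjoint. Write $\mu^*|L|=|M|+F$, with $|M|$ base point free, and let $F_{\mathfrak a}$ be the divisor defined by $\mathfrak a$. Define $D_\lambda$ by
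$$K_{\mathcal X'}+D_\lambda=\mu^*(K_{\mathcal X}+\beta\partial)+\tfrac\lambda eF_{\mathfrak a}-tF+\Theta.$$
Here $\Theta$ is a small invariant effective exceptional $\mathbf Q$-divisor such that $\mu^*R_{4+\epsilon}-\Theta$ is ample. We take its coefficients less than $t$, and so small that those of $D_0$ are less than one. Then
$$M-K_{\mathcal X'}-D_\lambda\equiv(1-t)M+\tfrac\lambda e(e\mu^*H-F_{\mathfrak a})+\mu^*R_\lambda-\Theta$$
is ample.

By assumption there is a divisorial valuation over $\tilde Y$ with $(4+\epsilon)v(\Delta)\ge A(v)$. Its pullback to $\mathcal X$ has value zero on $\partial$ and $F$. So $D_{4+\epsilon}$ has a coefficient which is at least one.

Let $\lambda$ be the first value for which $D_\lambda$ has a component $E$ of coefficient one. Let $\mathcal E$ be the sum of the divisors in the orbit of $E$. Lower all other coefficients equal to one slightly, keeping the ampleness above. The round-down of the resulting divisor is $\mathcal E-N$, where $N$ is effective, has no component in common with $\mathcal E$, and is at most $F$ plus an exceptional divisor.

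By Kawamata–Viehweg vanishing, the restriction
$$H^0(\mathcal X',M+N)\to H^0(\mathcal E,M+N)$$
is surjective. The source has dimension at most $h^0(L)$. The components of $\mathcal E$ are disjoint, and each carries a nonzero section. So there are at most $h^0(L)$ of them. By (5.2.1) and (2.1), $E$ is invariant under some $A_B$ with $|B|\ge(1-\delta_1)m$.

Let $v=\operatorname{ord}_E$. Since $E$ has coefficient one in $D_\lambda$,
$$\lambda v(\Delta)\ge A(v)-\beta v(\partial)-t\ge(1-2t)A(v).$$
So $(4+\epsilon_0)\Delta$ is not klt along the image of $E$ in $\tilde Y$. The preimage of this subvariety in $X^s$ is irreducible and $A_B$-invariant, contrary to (5.1). $\square$

## 6. Proof of the main results

Recall that a linear map of finite order with eigenvalues $e^{2\pi i\alpha_j}$, where $0\le\alpha_j<1$, has *age* $\sum\alpha_j$.

**6.1 Lemma.** *Let $1\ne\sigma\in S_m$ fix a point of $\tilde Y$, and let $\nu$ be its number of cycles. Either its age at that point is at least $m/20-15$, or its fixed locus there is a diagonal of codimension $3(m-\nu)$ and its age is $\frac32(m-\nu)$.*

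*Proof.* Lift the point to $p\in X^s$, and let $g\in PGL_4$ satisfy $g\sigma p=p$. If $g=1$, then $\sigma$ acts on $T_pX$ as three copies of the permutation representation, and trivially on the tangent space to the orbit. This is the second case.

Let $g\ne1$. It suffices to show that $g\sigma$ has age at least $m/20$ on $T_pX$. A cycle of length $l\ge2$ contributes at least $\frac32(l-1)\ge l/2$. So we may assume that $\sigma$ moves fewer than $m/10$ indices.

The other points are eigenvectors of $g$. By stability, each eigenspace contains at least $m/4-m/10$ of them. Two points from different eigenspaces contribute mutually inverse eigenvalues different from one, and so add at least one to the age. $\square$

**6.2** In particular $\tilde Y\to Y$ is unramified in codimension one. Every divisor on $Y$ pulls back to a multiple of $H$. So $Y$ is a $\mathbf Q$-factorial Fano variety of Picard number one, with $-K_Y\equiv4H$.

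Let $E$ be an exceptional prime divisor over $Y$, with log discrepancy $A$. Extend $\operatorname{ord}_E$ to a valuation $v$ on $\tilde Y$, with centre $C$. Then $A=A(v)$.

Let $\sigma$ generate the inertia group of $v$, of order $r$, and act on a uniformizer by $e^{2\pi i/r}$. At a general point of $C$ choose coordinates $z_j$ with $\sigma^*z_j=e^{2\pi i\alpha_j}z_j$, such that $C$ is defined by some of them. Then $v(z_j)\equiv\alpha_j \bmod\mathbf Z$, so
$$A\ge\sum v(z_j)\ge\sum\alpha_j+\operatorname{codim}(C,\mathrm{Fix}\,\sigma).$$
Applying (6.1) when $\sigma\ne1$, we find:

i) either $A\ge m/20-15$, or $\operatorname{codim}C\le2A$;

ii) either $A\ge2$, or $A\ge3/2$ and $C$ is a diagonal $\{p_i=p_j\}$.

Thus $Y$ is terminal.

**6.3** *Proof of* (0.2). Let $\mathcal M$ be a linear system on $Y$ without fixed components, of class $eH$. By the Noether–Fano criterion ([Corti 1995], cf. [Cheltsov, Shramov 2008]), superrigidity follows if every such pair $(Y,\frac4e\mathcal M)$ is canonical.

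The system $\mathcal M$ defines an ideal $\mathfrak a$ and a $\mathbf Q$-ideal $\Delta=\frac1e\mathfrak a$ as in section 5. In the notation of (6.2) we have to prove
$$4v(\Delta)\le A-1.$$

By (5.2), $(4+\epsilon)v(\Delta)<A$. This suffices if $A\ge A_0=1+4/\epsilon$.

Let $2\le A<A_0$. Then $C$ has codimension at most $2A_0$ by i). By (3.1), $\lambda\Delta$ is klt at the generic point of $C$ for every $\lambda<8$. So $4v(\Delta)\le A/2\le A-1$.

Let $A<2$. Then $C$ is a diagonal by ii). By (1.1.1), and (1.2) with $c=0$, the proper closed set $Z(12\Delta)$ contains no diagonal $\{p_i=p_j\}$. So $4v(\Delta)<A/3\le A-1$.

Thus $Y$ is birationally superrigid. It is singular, so it is not isomorphic to a projective space, and therefore not birational to one.

It remains to prove stable rationality. The map $\mathrm{Sym}^m\mathbf P\dashrightarrow Y$ is generically a $PGL_4$-torsor. The associated Severi–Brauer threefold over $\mathbf C(Y)$ carries a zero-cycle of odd degree $m$, so the torsor is trivial. Hence $Y\times PGL_4$ is birational to $\mathrm{Sym}^m\mathbf P$, which is rational by [Mattuck 1968]. $\square$

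*Proof of* (0.3). The columns of a general $4\times m$ matrix are $m$ points of $\mathbf P$. The group $N_m$ rescales and permutes them, and $GL_4$ changes coordinates. So the field of invariants is $\mathbf C(Y)$. $\square$

## References

[Ananyan, Hochster] *Ananyan, T., Hochster, M.:* Small subalgebras of polynomial rings and Stillman's conjecture, J. Amer. Math. Soc. **33** (2020), 291–309

[Barth, Van de Ven] *Barth, W., Van de Ven, A.:* A decomposability criterion for algebraic 2-bundles on projective spaces, Invent. Math. **25** (1974), 91–106

[BCSS] *Beauville, A., Colliot-Thélène, J.-L., Sansuc, J.-J., Swinnerton-Dyer, P.:* Variétés stablement rationnelles non rationnelles, Ann. of Math. **121** (1985), 283–318

[Beilinson] *Beilinson, A.:* Coherent sheaves on $\mathbf P^n$ and problems of linear algebra, Funct. Anal. Appl. **12** (1978), 214–216

[Bogomolov, Katsylo] *Bogomolov, F., Katsylo, P.:* Rationality of some quotient varieties, Math. USSR-Sb. **54** (1986), 571–576

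[Böhning] *Böhning, C.:* The rationality problem in invariant theory, arXiv:0904.0899 (2009)

[Cheltsov, Shramov] *Cheltsov, I., Shramov, C.:* Log canonical thresholds of smooth Fano threefolds, Russian Math. Surveys **63** (2008), 859–958

[Corti] *Corti, A.:* Factoring birational maps of threefolds after Sarkisov, J. Algebraic Geom. **4** (1995), 223–254

[Dixon, Mortimer] *Dixon, J., Mortimer, B.:* Permutation groups, GTM **163**, Springer-Verlag, 1996

[Dolgachev, Ortland] *Dolgachev, I., Ortland, D.:* Point sets in projective spaces and theta functions, Astérisque **165** (1988)

[Gong, Xu] *Gong, T., Xu, S.:* Irrationality of the first stabilization of a complex smooth cubic threefold, arXiv:2609.21642 (2026)

[Iskovskikh, Manin] *Iskovskikh, V., Manin, Yu.:* Three-dimensional quartics and counterexamples to the Lüroth problem, Math. USSR-Sb. **15** (1971), 141–166

[Katsylo] *Katsylo, P.:* The rationality of moduli spaces of hyperelliptic curves, Math. USSR-Izv. **25** (1985), 45–50

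[Kawamata] *Kawamata, Y.:* On Fujita's freeness conjecture for 3-folds and 4-folds, Math. Ann. **308** (1997), 491–505

*Kawamata, Y.:* Subadjunction of log canonical divisors II, Amer. J. Math. **120** (1998), 893–899

[Lazarsfeld] *Lazarsfeld, R.:* Positivity in algebraic geometry II, Springer-Verlag, 2004

[Levy] *Levy, A.:* The space of morphisms on projective space, Acta Arith. **146** (2011), 13–31

[Mattuck] *Mattuck, A.:* The field of multisymmetric functions, Proc. Amer. Math. Soc. **19** (1968), 764–765

[OSS] *Okonek, C., Schneider, M., Spindler, H.:* Vector bundles on complex projective spaces, Birkhäuser, 1980

[Zhuang] *Zhuang, Z.:* Birational superrigidity and K-stability of Fano complete intersections of index 1, with an appendix by Z. Zhuang and C. Stibitz, Duke Math. J. **169** (2020), 2205–2229
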